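# Approximate controllability of the bilinear Schrödinger equation is equivalent to the absence of symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $i\dot z=(-\Delta+V+u(t)Q)z$ on a smooth bounded domain, with one scalar control. We prove that it is approximately controllable if and only if $-\Delta+V$ and $Q$ have no common nontrivial closed invariant subspace. No non-resonance or simplicity assumption is made. In that case, finitely many states can be steered simultaneously, in every Sobolev norm and without loss of derivatives, by arbitrarily small smooth controls. We deduce that one explicit open dense set of control potentials works for all $V$, and we classify the controllable pairs $(V,Q)$ in dimension one.

## 1. Introduction

Let $D\subset\mathbb R^m$ be a bounded connected open set with smooth boundary. Let $V\in C^\infty(\bar D,\mathbb R)$ and $Q\in C(\bar D,\mathbb R)$. Let $H=-\Delta+V$ on $\mathcal H=L^2(D)$ with Dirichlet conditions, with lowest eigenvalue $\lambda_1$ and ground state $e_1>0$. We write $U_T(u)$ for the propagator of
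$$i\dot z=Hz+u(t)Qz,\qquad u(t)\in\mathbb R. \tag{1}$$
The space $\mathcal H^s$ is the domain of $(H-\lambda_1+1)^{s/2}$, with norm $\|z\|_s=\|(H-\lambda_1+1)^{s/2}z\|$. It is the space $H^s_{(V)}$ of [15], and its norm dominates the $H^s$ norm.

### Known results

Nersesyan [15] proved that for each $V$ there is a residual set of smooth $Q$ for which every unit vector of $\mathcal H^s$ can be steered close to $e_1$ in $H^{s-\delta}$, $\delta>0$. His basic hypotheses are that $\langle Qe_1,e_j\rangle\ne0$ for all $j\ge2$ and that the gaps $\lambda_j-\lambda_1$ are non-resonant.

Chambrion, Mason, Sigalotti and Boscain [7] proved approximate controllability in $L^2$ under rational independence of the gaps and a connectedness condition. The strongest general criteria I know are the following.

- A non-resonant connectedness chain implies simultaneous approximate controllability in $L^2$ (Boscain, Caponigro, Chambrion and Sigalotti [3]).
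- So does the weaker Lie–Galerkin condition. It also gives higher norms under an additional weak-coupling hypothesis (Boscain, Caponigro and Sigalotti [4]). See [5] for further results in higher norms and [9] for an operator-algebraic approach.

Mason and Sigalotti [12] proved genericity, in the residual sense, separately in $V$ and in $Q$. In dimension one, Morancey and Nersesyan [13] proved simultaneous global exact controllability for every $V$ and generic $Q$. Recent work [2, 16, 17] gives small-time results for special families of control potentials on manifolds without boundary.

All of these are sufficient conditions. To my knowledge, no necessary and sufficient condition was known for (1), nor was it known that the controllable potentials contain an open dense set.

### New results

Call $(H,Q)$ *irreducible* if every bounded operator commuting with $Q$ and with all $e^{itH}$ is scalar. Equivalently, these operators have no common nontrivial closed invariant subspace.

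**Theorem 1.** *The following are equivalent.*

(a) *$(H,Q)$ is irreducible.*

(b) *Every unit vector can be steered arbitrarily close to $e_1$ in $L^2$ by integrable controls.*

(c) *Let $s\ge0$, $k,n\in\mathbb N$ and $\varepsilon>0$, and let $(z_j)_{j\le n}$, $(y_j)_{j\le n}$ be $L^2$-orthonormal families in $\mathcal H^s$. For every sufficiently large $T$ there is $u\in C_c^\infty(0,T)$ with*
$$\|u\|_{C^k}<\varepsilon,\qquad \|U_T(u)z_j-y_j\|_s<\varepsilon\quad(j\le n).$$

When these conditions hold we say that (1) is *controllable*.

For smooth $Q$, put $Q_0=Q$, $Q_{k+1}=\nabla Q\cdot\nabla Q_k$ and $\Psi_Q=(Q_0,\dots,Q_m):\bar D\to\mathbb R^{m+1}$. Let $\mathcal O$ be the set of $Q\in C^\infty(\bar D,\mathbb R)$ for which there is $x_0\in D$ such that $d\Psi_Q(x_0)$ is injective and the value $\Psi_Q(x_0)$ is taken only at $x_0$.

**Theorem 2.**

(i) *If $H$ has simple spectrum, with eigenbasis $(e_j)$, then (1) is controllable if and only if the graph with edges $\{j,k\}$, $\langle Qe_j,e_k\rangle\neq0$, is connected.*

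(ii) *$\mathcal O$ is open and dense in $C^\infty(\bar D,\mathbb R)$. If $Q\in\mathcal O$, then (1) is controllable for every $V$.*

(iii) *Let $D=(0,L)$ and $\rho_n(x)=\operatorname{dist}(x,\frac{2L}{n}\mathbb Z)$. Then (1) fails to be controllable exactly when $Q$ is constant, or $V$ and $Q$ are both functions of $\rho_n$ for some integer $n\ge2$.*

(iv) *Let $D\subset\mathbb R^2$ be convex, and let $Q$ have a unique maximum point and a unique minimum point in $\bar D$. Then (1) fails to be controllable exactly when the reflection in the line through these points preserves $D$, $V$ and $Q$.*

Thus the hypotheses of [15] are replaced by a necessary and sufficient one. Its residual set, which depends on $V$, is replaced by an open dense set which does not. The loss of derivatives disappears and the targets are arbitrary. Part (iv) settles the dipole case $Q=x_1$ on every smooth strictly convex planar domain. We obtain no bound on the control time.

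Theorem 1 is not a general fact about operators, and it fails for domains with corners. Take $D=(0,1)\times(0,a)$ with $a^2$ irrational, $V=0$ and $Q=x_1+x_2$. The spectrum is simple and the graph in (i) is connected, so (a) holds. But every propagator is a tensor product, so (b) fails.

### Method

Write $\hat A=A\otimes1+1\otimes A$, and let $J$ be the flip on $\mathcal H\otimes\mathcal H$. Commuting with an unbounded self-adjoint operator means commuting with its unitary group. We prove two propositions.

**Proposition A.** *If $(H,Q)$ is irreducible, then every bounded operator commuting with $\hat H$ and $\hat Q$ has the form $a+bJ$.*

**Proposition B.** *Let $H$ be any self-adjoint operator that is bounded below and has compact resolvent, on an infinite-dimensional Hilbert space. Let $Q$ be bounded and self-adjoint. If every bounded operator commuting with $\hat H$ and $\hat Q$ has the form $a+bJ$, then (c) holds.*

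**Proof of Theorem 1.** The propositions give (a)⇒(c), and (c)⇒(b) is trivial. If (a) fails, a projection other than $0$ and $1$ commutes with all propagators. Then (b) would put $e_1$ in both its range and its kernel. ∎

Proposition A uses the geometry of $D$ and is proved in Sections 2–4. Proposition B, proved in Section 5, is an infinite-dimensional version of the tensor-square criterion of Zeier and Schulte-Herbrüggen [20].

*Notation.* Put $A(t)=e^{itH}Ae^{-itH}$. A bounded operator $A$ has *degree* $\omega$ if $A(t)=e^{i\omega t}A$. If $P_\lambda$ denotes the eigenprojections of $H$, the degree-$\omega$ part of $A$ is
$$A^{[\omega]}=\sum_\lambda P_{\lambda+\omega}AP_\lambda=\operatorname*{s-lim}_{T\to\infty}\frac1T\int_0^Te^{-i\omega t}A(t)\,dt .$$
Functions are identified with multiplication operators, and a prime on an algebra denotes its commutant.

## 2. An equidistant decomposition

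Let $d$ be the intrinsic path metric of $\bar D$. Since the boundary is smooth, $(\bar D,d)$ is a compact geodesic space with the usual topology, and distances between interior points may be computed with paths in $D$. Give $\bar D^2$ the $\ell^2$ product metric, also denoted by $d$.

Let $H_1=H$ and $H_2=\hat H$. Thus $H_N$ is a Dirichlet Schrödinger operator on $D^N$. For a nonempty open set $U\subset D^N$, $\psi\in L^2(D^N)$ and $T>0$, we have
$$\cos(t\sqrt{H_N})\psi=0\text{ on }U\text{ for all }|t|<T\iff\psi=0\text{ on }\{d(\cdot,U)<T\}. \tag{2}$$
The implication ⇐ is finite speed of propagation. The implication ⇒ follows, after mollifying in $t$, from Tataru's theorem [19] in its global form (see [11]):

> Let $\Omega$ be a connected open subset of Euclidean space, $U\subset\Omega$ open, and $q$ smooth and independent of time. If a smooth solution of $\partial_t^2w-\Delta w+qw=0$ on $(-T,T)\times\Omega$ vanishes on $(-T,T)\times U$, then $w(0,z)=0$ whenever $z$ is joined to $U$ by a path in $\Omega$ of length less than $T$.

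This is an interior statement, so the corners of $D^2$ play no role.

Let $\mathcal M_1$ be the von Neumann algebra generated by $Q$ and the $e^{itH}$. Let $\mathcal M_2$ be the one generated by $\hat Q$ and the $e^{it\hat H}$. Put $\mathcal C_N=C(\bar D^N)\cap\mathcal M_N$, and write $z\sim z'$ if $F(z)=F(z')$ for all $F\in\mathcal C_N$.

A function is *invariant* if it is constant on classes. A set is *saturated* if it is a union of classes. By Stone–Weierstrass, $\mathcal C_N$ consists exactly of the continuous invariant functions.

**Lemma 3.** *If $z\sim z'$ and $w\in\bar D^N$, there is $w'\sim w$ with $d(z',w')\le d(z,w)$.*

*Proof.* We recover distances from waves, as in Belishev's boundary control method [1]. Let $L$ be the class of $w$. Since $\mathcal C_N$ is separable, $L$ is the zero set of some $F\ge0$ in $\mathcal C_N$. Put $U=\{F<\eta\}$, so that $1_U\in\mathcal M_N$.

The subspace defined by the left side of (2) is invariant under $\mathcal M_N'$. Hence its projection, the indicator of $\{d(\cdot,U)\ge T\}$, lies in $\mathcal M_N$. Integrating in $T$ gives $d(\cdot,U)\in\mathcal C_N$. Letting $\eta\to0$ shows that $d(\cdot,L)$ is invariant. Take for $w'$ a point of $L$ nearest to $z'$. ∎

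## 3. Additive functions form an algebra

In this section $N=2$. Call $f\in C(\bar D,\mathbb R)$ *additive* if $f(x)+f(y)$ is invariant. The additive functions form a vector space containing $Q$ and the constants.

**Proposition 4.** *If $f$ is additive, so is $f^2$.*

### Preliminaries

Call $E\subset\bar D$ *stable* if $E\times E$ is saturated. Let $\mathcal K$ be the family of nonempty compact stable sets. Topological notions are relative to $\bar D$. Lemma 3 has the following consequences.

**(F1)** The distance to a nonempty saturated set is invariant. Hence closures and interiors of saturated sets are saturated. Stability is therefore preserved by intersections, increasing unions, closures and interiors, and $\mathcal K$ is closed under Hausdorff limits.

**(F2)** If $K\in\mathcal K$, then $d(\cdot,K)^2$ is additive. If also $f$ is additive, the sets $\operatorname{argmin}_Kf$ and $\operatorname{argmax}_Kf$ belong to $\mathcal K$.

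**(F3)** If $F$ is continuous and invariant, then $z\mapsto\max_{d(z,w)\le t}F(w)$ and $z\mapsto\min_w\{F(w)+d(z,w)^2/2t\}$ are invariant. So the operators
$$L_t^-f(x)=\min_y\Big\{f(y)+\frac{d(x,y)^2}{2t}\Big\},\qquad L_t^+f=-L_t^-(-f)$$
preserve additivity. The extremizers lie within $(2t\operatorname{osc}f)^{1/2}$ of $x$.

**(F4)** For a nonempty closed set $F$ and $0<t<1$, put
$$I_t(z,F)=\{w:\ d(z,w)=t\,d(z,F),\ \ d(w,F)=(1-t)\,d(z,F)\}\neq\emptyset.$$
Suppose $F$ is saturated. If $z\sim z'$, every point of $I_t(z,F)$ is equivalent to a point of $I_t(z',F)$. Also $\bigcup_zI_t(z,F)$ is saturated. Both claims follow from Lemma 3 and the triangle inequality. The equality case of Minkowski's inequality gives
$$I_t((x,y),K\times K)=I_t(x,K)\times I_t(y,K).$$

Let $\nu$ be the inward unit normal and $\delta=\operatorname{dist}(\cdot,\partial D)$. Below, $B(p,R)$ is a Euclidean ball. Let $p_0\in\bar D$ be farthest from the origin. If $m\ge2$, the second fundamental form at $p_0$ is definite. So, in every dimension, for small $R$ the set $C=\bar D\cap\bar B(p_0,R)$ is convex and
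$$(x-q)\cdot\nu(q)>0\qquad(q\in C\cap\partial D,\ x\in C\setminus\{q\}). \tag{3}$$
On $C$ the metric $d$ is Euclidean. Let $\Gamma$ be a connected open neighbourhood of $p_0$ in $\partial D\cap B(p_0,R/4)$.

### Proof of Proposition 4

We may assume that some additive function is nonconstant. We shall construct a nonempty compact set $A$ on which every additive function is constant, such that $(A\times\bar D)\cup(\bar D\times A)$ is saturated.

**Step 1.** *There are $p\in\Gamma$ and an additive function $\phi$, of class $C^{1,1}$ near $p$ in $\bar D$, with $\nabla\phi(p)\ne0$.*

By (F2) there is $K\in\mathcal K$ with $p_0\notin K$. Put $g=d(\cdot,K)^2$.

Suppose first that $g$ equals a constant $\ell^2$ on $\Gamma$, where $\ell>0$. A shortest path from $q\in\Gamma$ to $K$ starts with a segment $q+tv$, where $|v|=1$ and $0\le t\le\min(\ell,R/2)$. Since $d(q+tv,K)=\ell-t$, we have $|q+tv-q'|\ge t$ for all $q'\in\Gamma$, with equality at $q'=q$. Hence $v=\nu(q)$. So $g=(\ell-\delta)^2$ near $p_0$, and we take $\phi=g$, $p=p_0$.

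Otherwise we use the Lasry–Lions regularization [10], $\phi=L_t^+L_{2t}^-g$. It converges uniformly to $g$ as $t\to0$, so it is nonconstant on $\Gamma$ for small $t$. For small $t$, by (F3), it agrees on $\bar D\cap B(p_0,R/2)$ with
$$v(x)=\max_{y\in C}\Big\{h(y)-\frac{|x-y|^2}{2t}\Big\},\qquad h(y)=\min_{z\in C}\Big\{g(z)+\frac{|y-z|^2}{4t}\Big\}.$$
The function $v+|x|^2/2t$ is convex on $\mathbb R^m$. Moreover
$$v(x)-\frac{|x|^2}{2t}=\max_{y\in C}\Big\{\Big(h(y)-\frac{|y|^2}{4t}\Big)-\frac{|2x-y|^2}{4t}\Big\}$$
is concave, because the expression in braces is jointly concave and $C$ is convex. Thus $v\in C^{1,1}$, and its gradient is nonzero at some $p\in\Gamma$.

**Step 2.** *There are an open stable set $O$ and a ball $B=B(p,\epsilon)$ with $D\cap B\subset O$ and $p\notin O$.*

Changing the sign of $\phi$ if necessary, assume $\nabla\phi(p)\cdot\nu(p)\le0$. Choose $\epsilon$ so that $\bar D\cap B(p,2\epsilon)$ lies in $C$ and $\phi$ is $C^{1,1}$ there.

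Let $M_t$ be the set of points that minimize $\phi+d(x,\cdot)^2/2t$ for some $x\in\bar D$. It is the zero set of the nonnegative additive function $\phi-L_t^+L_t^-\phi$, so it is stable.

For small $t$ we have $p\notin M_t$. Otherwise the corresponding $x$ lies in $C$, and
$$\nabla\phi(p)+(p-x)/t=\lambda\nu(p)\quad\text{for some }\lambda\ge0.$$
This gives $(x-p)\cdot\nu(p)\le0$, so $x=p$ by (3). Then $\lambda=\nabla\phi(p)\cdot\nu(p)\le0$, which forces $\nabla\phi(p)=0$, a contradiction.

On the other hand, each compact subset of $D\cap B$ lies in $M_t$ for all small $t$. Indeed, for $z$ in that subset take $x=z+t\nabla\phi(z)\in D\cap B$. All minimizers of $\phi+d(x,\cdot)^2/2t$ lie in $\bar D\cap B(p,2\epsilon)$. On this convex set the function is convex, and $z$ is a critical point.

So we can take $O=\bigcup_{\tau>0}\operatorname{int}\bigcap_{0<t<\tau}M_t$.

**Step 3.** *Construction of $A$.*

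Put $P=\bar D\setminus O$, $Z=\bar O\in\mathcal K$ and $r=d(\cdot,P)$. Then $Z$ is a neighbourhood of $p$, and $r\ge\delta$ near $p$. For $x\in P$ and $K\in\mathcal K$ define
$$\sigma(x)=\limsup_{t\downarrow0}\frac1t\max_{d(x,\cdot)\le t}r,\qquad w_K(x)=\limsup_{t\downarrow0}\frac1t\max_{I_t(x,K)}r .$$
Then $\sigma(p)=1$ and $w_K(x)\le d(x,K)$. If $p\notin K$, then $w_K(p)>0$, because by (3) a shortest path from $p$ to $K$ leaves $\partial D$ transversally. Set
$$A^\circ=\{x\in P:\ \sigma(x)=1,\ w_K(x)=w_K(p)\text{ for all }K\in\mathcal K\},\qquad A=\overline{A^\circ}.$$
Thus $p\in A\subset P\cap Z$.

The function $\mathbf r(x,y)=\min(r(x),r(y))$ is the distance to the complement of $O\times O$, so it is invariant. On its zero set define $\boldsymbol\sigma$ and $\mathbf w_K$ by the same formulas, with $\mathbf r$ and $K\times K$ in place of $r$ and $K$. They are invariant by (F3) and (F4).

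On $P\times P$ we have $\boldsymbol\sigma\le1/\sqrt2$. At $(x,y)\in P\times O$ we have $\boldsymbol\sigma=\sigma(x)$ and $\mathbf w_K=w_K(x)$, and symmetrically on $O\times P$. Hence $(A^\circ\times O)\cup(O\times A^\circ)$ is saturated. Taking closures,
$$(A\times Z)\cup(Z\times A)\ \text{ is saturated.} \tag{4}$$

Since $d(A,K)\ge w_K(p)$, *every $K\in\mathcal K$ that meets $A$ contains $p$.* By Blaschke's selection theorem and (F1), it follows that
$$K_n\in\mathcal K,\quad d(K_n,A)\to0\quad\Longrightarrow\quad d(p,K_n)\to0. \tag{5}$$
Here the distance between two sets is the infimum of the distances between their points.

**Step 4.** *$A\in\mathcal K$, and every additive function is constant on $A$.*

For small $c>0$, the set $Z_c=\{x\in Z:d(x,A)\ge c\}$ is nonempty. It is stable, since $Z_c\times Z_c$ consists of the points of $Z\times Z$ at distance at least $c$ from the set (4). Put $K_c=\operatorname{argmax}_Zd(\cdot,Z_c)\in\mathcal K$.

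On $A$ we have $d(\cdot,Z_c)\ge c$. Hence $K_c$ is disjoint from $Z_c$ and lies within distance $c$ of $A$. By (5) there are $k_c\in K_c$ with $k_c\to p$ as $c\to0$.

Move from $k_c$ a distance $c$ along the inward normal line through $k_c$. For small $c$ we reach a point of $D\cap B\subset Z$ at which $d(\cdot,A)\ge r\ge\delta\ge c$. This point is in $Z_c$. Therefore $\max_Zd(\cdot,Z_c)=c$, and $A\subset K_c$. So $A$ is the intersection of the $K_c$ over small $c$, and $A\in\mathcal K$.

If $f$ is additive, $\operatorname{argmin}_Af$ and $\operatorname{argmax}_Af$ belong to $\mathcal K$ and meet $A$. Both contain $p$, so $f$ is constant on $A$.

**Step 5.** *The set $A^\sharp=(A\times\bar D)\cup(\bar D\times A)$ is saturated.*

By (F4), $A_t=\bigcup_yI_t(y,A)$ belongs to $\mathcal K$. It lies within distance $(1-t)\operatorname{diam}\bar D$ of $A$. By (5), for $t$ near $1$ the set $\operatorname{argmax}_{A_t}d(\cdot,Z)\in\mathcal K$ meets the neighbourhood $Z$ of $p$. Hence $A_t\subset Z$. Fix such a $t$.

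Let $(a,y)\sim(x',y')$ with $a\in A$, and choose $\tilde y\in I_t(y,A)\subset Z$. By (F4), $(a,\tilde y)$ is equivalent to a point of $I_t(x',A)\times I_t(y',A)$. By (4), one coordinate of that point is in $A$. So $(1-t)d(x',A)=0$ or $(1-t)d(y',A)=0$, that is, $(x',y')\in A^\sharp$. Points $(y,a)$ are treated in the same way.

**Step 6.** *Conclusion.*

Let $f$ be additive and $(x,y)\sim(x',y')$. Suppose, say, that $d(x,A)\le d(y,A)$. Then some point $(a,y)$ with $a\in A$ is nearest to $(x,y)$ in $A^\sharp$. By Lemma 3 and Step 5, it is equivalent to a point of $A^\sharp$ nearest to $(x',y')$. Such a point is $(a',y')$ or $(x',a')$ with $a'\in A$.

Since $f(a)=f(a')$, we get $f(y)\in\{f(x'),f(y')\}$. As $f(x)+f(y)=f(x')+f(y')$, the two unordered pairs of values coincide. So $f^2$ is additive. ∎

## 4. Proof of Proposition A

Assume that $(H,Q)$ is irreducible. In particular $Q$ is nonconstant. Put
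$$\mathcal L=\{A\in B(\mathcal H):\hat A\in\mathcal M_2\}.$$
This is a weakly closed Lie algebra. It contains $Q$ and is preserved by $A\mapsto A^*$ and by $A\mapsto A(t)$.

**Step 1.** *An operator $W$ commuting with all $Q(t)$ is scalar.*

Each $W^{[\omega]}$ and its adjoint commute with $Q$. So $W^{[\omega]*}W^{[\omega]}$ commutes with $H$ and $Q$, and is scalar. For $\omega<0$ it annihilates $e_1$, so $W^{[\omega]}=0$. The same argument for $W^*$ handles $\omega>0$. Thus $W$ commutes with $H$ and is scalar.

**Step 2.** *Fine partitions in $\mathcal L$.*

The distance to a nonempty closed set has gradient of length one almost everywhere off that set. So its positive level sets are null. Let $K_0=\operatorname{argmin}Q$ and $K=\operatorname{argmax}d(\cdot,K_0)$. Then $K\in\mathcal K$ is null, and all level sets of the additive function $g=d(\cdot,K)^2$ are null.

By Proposition 4, $\mathcal L$ contains all polynomials in $Q$ and $g$, and hence all bounded Borel functions of $(Q,g)$. Let $\mathcal P_n\subset\mathcal L$ be the finite set of nonzero projections $1_{\{(Q,g)\in S\}}$, where $S$ runs over the half-open dyadic squares of side $2^{-n}$. Since $\{g(x)=g(y)\}$ is null in $D^2$,
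$$\Pi_n=\sum_{E\in\mathcal P_n}E\otimes E\longrightarrow0\quad\text{strongly.} \tag{6}$$

Let $A\in\mathcal L$ and let $E\neq F$ be in $\mathcal P_n$. Then
$$[E,[A,F]]=EAF+FAE,\qquad[E,EAF+FAE]=EAF-FAE,$$
so $EAF\in\mathcal L$. Let $\mathcal N$ be the von Neumann algebra generated by all the $\mathcal P_n$ and all these operators $EAF$.

**Step 3.** *$\mathcal N=B(\mathcal H)$.*

First we show that $[A,\mathcal N]\subset\mathcal N$ for $A\in\mathcal L$. It suffices to check this on generators. Given $n$, write $A=A^0+A^1$ with $A^0=\sum_{E\in\mathcal P_n}EAE$. Then $A^1\in\mathcal L\cap\mathcal N$, and $A^0\in\mathcal L$ commutes with $\mathcal P_n$. For a generator $EBF$ of level $n$, the commutator $[A^0,EBF]$ lies in $\mathcal L$ and equals $E[A^0,EBF]F$. So it is again a generator.

Every derivation of a von Neumann algebra is inner (Kadison and Sakai [18]). Hence each $A\in\mathcal L$ is a sum $A_1+A_2$ with $A_1\in\mathcal N$ and $A_2\in\mathcal N'$. The centre of $\mathcal N$ therefore commutes with $\mathcal L$. By Step 1, $\mathcal N$ is a factor.

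If $A\in\mathcal L$ is a projection, we may take $A_1$ and $A_2$ self-adjoint. A nonzero projection in a factor and a nonzero projection in its commutant have nonzero product. So the spectrum of $A$ contains $\operatorname{sp}A_1+\operatorname{sp}A_2$. Since it has at most two points, $A_1$ or $A_2$ is scalar. Thus $A\in\mathcal N\cup\mathcal N'$.

Apply this to $E(t)$, where $E\in\mathcal P_n$ and $E\ne1$. The sets $\{t:E(t)\in\mathcal N\}$ and $\{t:E(t)\in\mathcal N'\}$ are closed and disjoint, and they cover $\mathbb R$. The first contains $0$, so it is $\mathbb R$. Since $Q$ is a norm limit of linear combinations of elements of the $\mathcal P_n$, all $Q(t)$ lie in $\mathcal N$. Step 1 gives $\mathcal N=B(\mathcal H)$.

**Step 4.** *Conclusion.*

For $W\in\mathcal M_2'$ define
$$W_n=\sum_{E\ne F\in\mathcal P_n}(E\otimes F)W(E\otimes F),\qquad\|W_n\|\le\|W\|.$$
The operator $W$ commutes with $\hat E\hat F=E\otimes F+F\otimes E$ for $E\ne F$. Therefore
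$$W(1-\Pi_n)=W_n+(WJ)_nJ .$$
Since $WJ\in\mathcal M_2'$ as well, by (6) it suffices to prove that every weak limit point $W_\infty$ of $(W_n)$ is scalar.

Clearly $W_\infty$ commutes with $E\otimes1$ for all $E\in\bigcup_k\mathcal P_k$. Now let $a=EAF$ be a generator of level $k$, and let $n\ge k$. Take $E',F',G\in\mathcal P_n$ with $E'\le E$, $F'\le F$ and $G\ne E',F'$. Then $b=E'AF'\in\mathcal L$ satisfies
$$(E'\otimes G)\hat b=b\otimes G=\hat b(F'\otimes G).$$
Multiply $\hat bW=W\hat b$ by $E'\otimes G$ on the left and by $F'\otimes G$ on the right. This gives $(b\otimes G)W_n=W_n(b\otimes G)$.

Summing over $E',F',G$ shows that $W_n$ commutes with $(1-\Pi_n)(a\otimes1)(1-\Pi_n)$. By (6), these operators converge strongly to $a\otimes1$, and their adjoints converge strongly to its adjoint. So $W_\infty$ commutes with $a\otimes1$.

Thus $W_\infty$ commutes with $\mathcal N\otimes1$, and by symmetry with $1\otimes\mathcal N$. By Step 3 it is scalar. ∎

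## 5. Proof of Proposition B

The hypothesis implies that $(H,Q)$ is irreducible: if $A$ commutes with $H$ and $Q$, then $A\otimes1=a+bJ$, so $A$ is scalar.

### 5.1. A Lie algebra of reachable directions

We use resonant controls and recurrence, as in [6, 9], together with a bound in all the spaces $\mathcal H^s$. For real $u\in C_c^\infty(\mathbb R)$ let
$$S(u)=\sum_{n\ge0}(-i)^n\int_{t_1>\dots>t_n}u(t_1)\cdots u(t_n)\,Q(t_1)\cdots Q(t_n)\,dt .$$
Then $U_T(u)=e^{-iTH}S(u)$ if $\operatorname{supp}u\subset(0,T)$. Moreover
$$e^{i\tau H}S(u)=S(u(\cdot-\tau))\,e^{i\tau H}. \tag{7}$$

**Lemma 5.** *For $0\le s\le2k$, the norm of $S(u)$ on $\mathcal H^s$ is bounded in terms of $k$, $\|Q\|$ and $M=\sum_{j\le k}\|u^{(j)}\|_{L^1}$.*

*Proof.* We may add a constant to $H$ so that $\lambda_1=1$. For $j\le k$, the $j$-th $\tau$-derivative of the $n$-th term of $S(u(\cdot-\tau))$ has norm at most $n^j(M\|Q\|)^n/n!$. So for $z\in\mathcal H^{2k}$ the right side of (7), applied to $z$, is $C^k$ in $\tau$. Hence $S(u)z\in\mathcal H^{2k}$, and Leibniz's rule gives the bound for $s=2k$. Interpolation gives the rest. ∎

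Let $\mathcal B$ be the algebra of operators that are bounded on every $\mathcal H^s$, $s\ge0$. Say that a sequence in $\mathcal B$ *converges on the scale* if it converges strongly on every $\mathcal H^s$.

Let $\mathcal G$ be the set of unitaries $U\in\mathcal B$ with the following property. For all $s,k,\varepsilon$ and all finite families $z_j\in\mathcal H^s$, there is $u\in C_c^\infty(0,\infty)$ with $\|u\|_{C^k}<\varepsilon$ and $\|S(u)z_j-Uz_j\|_s<\varepsilon$.

A unitary in $\mathcal B$ that is a limit on the scale of elements of $\mathcal G$ belongs to $\mathcal G$. The set $\mathcal G$ is also closed under products. Indeed, by Dirichlet's approximation theorem there are $\tau_n\to\infty$ with $e^{\pm i\tau_nH}\to1$ on the scale. For large $n$ the supports of $u_1$ and $u_2(\cdot-\tau_n)$ are disjoint, and
$$S(u_1+u_2(\cdot-\tau_n))=e^{i\tau_nH}S(u_2)e^{-i\tau_nH}S(u_1)\longrightarrow S(u_2)S(u_1).$$
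To approximate $U_2U_1$ on the $z_j$, choose $u_2$ first, for the vectors $U_1z_j$, and then choose $u_1$.

Let $\mathfrak g$ be the set of skew-adjoint $X\in\mathcal B$ with $e^{tX}\in\mathcal G$ for all real $t$. The Lie product formula and the commutator formula converge in each Banach algebra $B(\mathcal H^s)$. Hence $\mathfrak g$ is a real Lie algebra.

Let $\mathfrak L^\omega$ be the space of elements of degree $\omega$ in $\mathfrak g+i\mathfrak g$. Then $[\mathfrak L^\omega,\mathfrak L^{\omega'}]\subset\mathfrak L^{\omega+\omega'}$ and $(\mathfrak L^\omega)^*=\mathfrak L^{-\omega}$.

**Lemma 6.**

(1) *$Q^{[\omega]}\in\mathfrak L^\omega$ for every $\omega$.*

(2) *Suppose that $X_n\in\mathfrak L^\omega$ converges to a bounded operator $X$, entrywise in an eigenbasis of $H$. If $\sup_n\|X_n\|<\infty$, or if $\omega=0$, then $X\in\mathfrak L^\omega$.*

*Proof.* (1) Take $c\in\mathbb C$ and a real $\theta\in C_c^\infty(0,1)$ with $\int\theta=1$. Put
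$$u_\eta(t)=\eta\,\theta(\eta t)(ce^{-i\omega t}+\bar ce^{i\omega t}).$$
As $\eta\to0$, these controls tend to zero in every $C^k$, and each derivative stays bounded in $L^1$.

Let $B(t)=(ce^{-i\omega t}+\bar ce^{i\omega t})Q(t)$. Its strong time average is $B_0=cQ^{[\omega]}+\bar cQ^{[-\omega]}$. We have $S(u_\eta)=\Phi_\eta(1)$, where
$$\Phi_\eta'=-i\theta(\tau)B(\tau/\eta)\Phi_\eta,\qquad\Phi_\eta(0)=1.$$
Define $\Phi_0$ in the same way with $B_0$, so that $\Phi_0(1)=e^{-iB_0}$. The operators $R_\eta(\tau)=\int_0^\tau(B(t/\eta)-B_0)\,dt$, $0\le\tau\le1$, are uniformly bounded and tend strongly to zero. Also
$$\Phi_\eta(1)^*\Phi_0(1)z-z=i\int_0^1\Phi_\eta^*R_\eta'\,\theta\Phi_0z\,d\tau .$$
Integrate by parts. Since $\Phi_\eta'$ is uniformly bounded, the result tends to zero by dominated convergence. Thus $S(u_\eta)\to e^{-iB_0}$ strongly on $\mathcal H$.

An operator $X$ of degree $\omega$ has norm at most $(1+|\omega|)^{s/2}\|X\|$ on $\mathcal H^s$, so $e^{-iB_0}\in\mathcal B$. By Lemma 5 and interpolation, the convergence holds in every $\mathcal H^s$ on eigenvectors. By Lemma 5 and density, it holds on the scale. Hence $-iB_0\in\mathfrak g$ for every $c$, which proves (1).

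(2) In the first case, $X_n$ and $X_n^*$ are uniformly bounded on each $\mathcal H^s$. They converge there on eigenvectors, since eigenspaces are finite-dimensional. So the exponentials of $t(X_n-X_n^*)$ and $it(X_n+X_n^*)$ converge on the scale. If $\omega=0$, these exponentials are isometries of every $\mathcal H^s$ and converge on each eigenspace, so the same conclusion holds. ∎

### 5.2. Roots

Choose a maximal commutative subspace $\mathfrak h\subset\mathfrak L^0$ closed under adjoints. By taking real and imaginary parts, every element of $\mathfrak L^0$ that commutes with $\mathfrak h$ lies in $\mathfrak h$. Choose an orthonormal eigenbasis $(e_j)$ of $H$ that diagonalizes $\mathfrak h$.

Let $\mathfrak t$ be the real span of $H$ and the self-adjoint elements of $\mathfrak h$. Define *weights* $\mu_j\in\mathfrak t^*$ by $he_j=\mu_j(h)e_j$. For $\alpha\in\mathfrak t^*$, let $\mathfrak L_\alpha$ consist of those $X\in\mathfrak L^{\alpha(H)}$ whose $(j,k)$ entry vanishes unless $\mu_j-\mu_k=\alpha$. Then
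$$\mathfrak L_0=\mathfrak h,\qquad[\mathfrak L_\alpha,\mathfrak L_\beta]\subset\mathfrak L_{\alpha+\beta},\qquad\mathfrak L_\alpha^*=\mathfrak L_{-\alpha}.$$
Call $\alpha\ne0$ a *root* if $\mathfrak L_\alpha\ne0$, and put $\mathfrak s=\sum_\alpha\mathfrak L_\alpha$, including $\alpha=0$.

Let $Q_{(\alpha)}$ be the matrix obtained from $Q$ by keeping only the entries with $\mu_j-\mu_k=\alpha$. Then
$$Q_{(\alpha)}\in\mathfrak L_\alpha. \tag{8}$$
To see this, let $h=h^*\in\mathfrak h$ and $X\in\mathfrak L^\omega$. The averages $\frac1T\int_0^Te^{-it\alpha(h)}e^{ith}Xe^{-ith}dt$ lie in the norm-closed space $\mathfrak L^\omega$ and have norm at most $\|X\|$. Their entrywise limit deletes the entries with $(\mu_j-\mu_k)(h)\neq\alpha(h)$. Start from $Q^{[\alpha(H)]}$, repeat this for countably many $h$, and use Lemma 6.

The next lemma is in the spirit of Neeb's work on integrable roots [14].

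**Lemma 7.** *Any finite number of root spaces lie in a finite-dimensional Lie subalgebra of $\mathfrak s$ that is closed under adjoints and under conjugation by $e^{ih}$, $h\in\mathfrak t$.*

*Proof.* Let $\alpha$ be a root, $0\ne X\in\mathfrak L_\alpha$ and $h=[X,X^*]\in\mathfrak h$. We claim that $\alpha(h)>0$. Replacing $X$ by $X^*$ does not change this number, so assume $\alpha(H)\ge0$.

For any weight $\mu$, only finitely many $\mu-n\alpha$, $n\ge0$, are weights, because $H$ has finitely many eigenvalues below any level. So there is a weight $\mu$ such that $X$ is nonzero on the weight space of $\mu$ and zero on that of $\mu-\alpha$. Take a unit vector $v$ of weight $\mu$ with $Xv\ne0$. Then $X^*v=0$ and $\mu(h)=-\|Xv\|^2<0$. Commuting $X^*$ through $X^{n+1}$ gives
$$\|X^{n+1}v\|^2=-\sum_{l=0}^n\big(\mu(h)+l\alpha(h)\big)\,\|X^nv\|^2 .$$
If $\alpha(h)\le0$, this contradicts the boundedness of $X$. The claim follows.

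Rescale $X$ to $X_\alpha$ so that $h_\alpha=[X_\alpha,X_\alpha^*]$ satisfies $\alpha(h_\alpha)=2$. Then $(X_\alpha,h_\alpha,X_\alpha^*)$ is an $\mathfrak{sl}_2$-triple. Since $h_\alpha$ is bounded, $X_\alpha$ is nilpotent. So the algebraic span of the $e_j$, and $\mathfrak s$ under the adjoint action, are sums of finite-dimensional $\mathfrak{sl}_2$-modules. Two consequences follow:

- $\beta(h_\alpha)\in\mathbb Z$ for every root $\beta$;
- $(\operatorname{ad}X_\alpha^*)^2$ is injective on $\mathfrak L_\beta$ whenever $\beta(h_\alpha)=2$.

Since $(\operatorname{ad}X_\alpha^*)^2\mathfrak L_\alpha\subset[X_\alpha^*,\mathfrak h]\subset\mathbb CX_\alpha^*$, every root space is one-dimensional.

Consider the additive map $\iota(\beta)=(\beta(h_\gamma))_\gamma$, where $\gamma$ runs over all roots. It is injective on roots. Indeed, suppose $\iota(\beta)=\iota(\alpha)$ for roots $\beta\neq\alpha$. Then $\beta(h_\alpha)=2$, so $[X_\alpha^*,X_\beta]\ne0$. Hence $\gamma=\beta-\alpha$ is a root with $\gamma(h_\gamma)=0$, which is impossible.

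Let $\Lambda$ be the group generated by the given roots. The real span of $\iota(\Lambda)$ is finite-dimensional, so finitely many coordinates $\gamma$ determine its elements. For a root $\beta$, the coordinate $\beta(h_\gamma)$ is an integer of modulus at most $2\|h_\gamma\|$. Thus $\Lambda$ contains finitely many roots. The corresponding $X_\beta$ and $h_\beta$ span the required subalgebra. ∎

### 5.3. Matrix units

Let $E_{jk}$ be the matrix units of the basis $(e_j)$.

**Lemma 8.** *$E_{jj}\in\mathfrak h$ for every $j$.*

*Proof.* Let $\mathcal A$ be the unital $*$-algebra generated by the spectral projections of $\hat H$ and the operators $\hat X$, $X\in\mathfrak s$. An operator $W\in\mathcal A'$ is block diagonal with finite blocks. So each entry of $[W,\hat Q]$ involves only finitely many entries of $Q$. By (8), these agree with the entries of some element of $\mathfrak s$. Hence $[W,\hat Q]=0$. By the hypothesis, $\mathcal A'=\operatorname{span}(1,J)$, so $\mathcal A$ is weakly dense in $\{J\}'$.

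By irreducibility, $Q$ has a nonzero entry at some $(i_0,j_0)$ with $i_0\ne j_0$. Since $\mathfrak h$ is diagonal, (8) shows that $\alpha_0=\mu_{i_0}-\mu_{j_0}$ is a root.

Let $N\ge i_0,j_0$. Let $\Pi$ be a finite-rank spectral projection of $\hat H$ whose range contains $e_i\otimes e_j$ for all $i,j\le N$. By finite dimensionality, $\Pi\mathcal A\Pi=\Pi\{J\}'\Pi$. This space is spanned by finitely many words in the generators, and these involve finitely many root spaces. Apply Lemma 7 to those root spaces and $\mathfrak L_{\alpha_0}$. Let $\mathfrak k$ be the skew-adjoint part of the resulting algebra.

The group generated by $e^Y$, $Y\in\mathfrak k$, and $e^{ih}$, $h\in\mathfrak t$, acts on $\mathfrak k$ by conjugation and preserves the operator norm. So it preserves some inner product on $\mathfrak k$. Take an orthonormal basis $(Y_l)$ for it, and form the Casimir operator
$$\Omega=\sum_lY_l\otimes Y_l .$$
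It commutes with $U\otimes U$ for every $U$ in that group. Hence it commutes with $\Pi$ and with the chosen words. Therefore $\Omega=a+bJ$ on the range of $\Pi$. Here
$$b=\langle\Omega(e_{i_0}\otimes e_{j_0}),e_{j_0}\otimes e_{i_0}\rangle=-\sum_l|\langle Y_le_{i_0},e_{j_0}\rangle|^2\neq0 .$$

For $j\le N$ put $Z_j=\sum_l\langle Y_le_j,e_j\rangle Y_l$. Since $\Omega$ commutes with $e^{ih}\otimes e^{ih}$ and $e_j$ is an eigenvector of $h$, the operator $Z_j$ commutes with all $e^{ih}$, $h\in\mathfrak t$. So $Z_j\in\mathfrak h$. For $i\le N$, its $i$-th diagonal entry is
$$\langle\Omega(e_i\otimes e_j),e_i\otimes e_j\rangle=a+b\delta_{ij}.$$
Thus, for $j<N$, the diagonal operator $(Z_j-Z_N)/b\in\mathfrak h$ agrees with $E_{jj}$ in its first $N-1$ entries. Let $N\to\infty$. Lemma 6(2) gives $E_{jj}\in\mathfrak L^0$, and therefore $E_{jj}\in\mathfrak h$. ∎

By Lemma 8, for $j\ne k$ the functional $\mu_j-\mu_k$ determines the pair $(j,k)$. So (8) gives $E_{jk}\in\mathfrak s$ whenever the $(j,k)$ entry of $Q$ is nonzero. The graph of these pairs is connected, by irreducibility. Taking commutators along paths, all $E_{jk}$ lie in $\mathfrak s$. Consequently $\mathcal G$ contains every unitary that acts on some $\operatorname{span}(e_1,\dots,e_N)$ and is the identity on its orthogonal complement.

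### 5.4. End of the proof

Let $(z_j)$ and $(y_j)$ be as in (c). We first find a small control with $S(u)z_j$ close to $y_j$ in $\mathcal H^s$. By truncating and orthonormalizing, we may assume that the $y_j$ are finite combinations of the $e_i$.

Let $\pi_N$ be the projection onto $\operatorname{span}(e_1,\dots,e_N)$. The Gram matrix $G_N$ of $(\pi_Nz_j)$ tends to the identity. Applying $G_N^{1/2}$ to the family $(y_j)$ gives a family $(y_j^N)$ with Gram matrix $G_N$, and $y_j^N\to y_j$ in $\mathcal H^s$. For large $N$ there is a unitary $U_N\in\mathcal G$, equal to the identity on $\ker\pi_N$, with $U_N\pi_Nz_j=y_j^N$. Then
$$U_Nz_j=y_j^N+(1-\pi_N)z_j\longrightarrow y_j\quad\text{in }\mathcal H^s .$$
The definition of $\mathcal G$ now supplies the control.

Finally, for the original targets, the set $\{(e^{iTH}y_j)_j:T\in\mathbb R\}$ is precompact in $(\mathcal H^s)^n$. Apply the preceding result, with accuracy $\varepsilon/2$, to each member of a finite $\varepsilon/2$-net of this set. If $T$ lies beyond the supports of the resulting controls, one of them satisfies
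$$\|U_T(u)z_j-y_j\|_s=\|S(u)z_j-e^{iTH}y_j\|_s<\varepsilon\qquad(j\le n).$$
This proves Proposition B and completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

By Theorem 1 we only need to decide irreducibility. We use the relation $\sim$ of Section 2 with $N=1$.

**Lemma 9.** *If every point of a nonempty open set $U\subset D$ is alone in its class, then $(H,Q)$ is irreducible.*

*Proof.* The hypothesis gives $C_c(U)\subset\mathcal M_1$. Let $W\in\mathcal M_1'$. Since $\lambda_1$ is simple, $We_1=ce_1$. So $W-c$ vanishes on $C_c(U)e_1$, and hence on $L^2(U)$. Thus $(W-c)^*$ maps each eigenspace of $H$ to functions in that eigenspace which vanish on $U$. By elliptic unique continuation, $(W-c)^*=0$. ∎

**Lemma 10.** *Let $G$ be open and let $\gamma_1,\dots,\gamma_n$ be Euclidean isometries. Suppose the sets $\gamma_j(G)\subset D$ are disjoint and cover $D$ up to a null set. If $\{\gamma_1x,\dots,\gamma_nx\}$ is a class for every $x\in G$, then $V$ is invariant.*

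*Proof.* Identify $\mathcal H$ with $L^2(G,\mathbb C^n)$, so that $V$ becomes a diagonal matrix function. An operator $W\in\mathcal M_1'$ commutes with the scalar functions in $C_c(G)$. It is therefore multiplication by a bounded matrix function. For $\varphi\in C_c^\infty(G,\mathbb C^n)$, the identity $HW\varphi=WH\varphi$ reads
$$-(\Delta W)\varphi-2\nabla W\cdot\nabla\varphi+[V,W]\varphi=0$$
in the sense of distributions. Taking $\varphi$ locally constant and then locally linear gives $\nabla W=0$ and $[V,W]=0$. Hence $V\in\mathcal M_1$. ∎

**(i)** An operator commuting with $H$ is diagonal. It commutes with $Q$ exactly when its entries are constant on the components of the graph.

**(ii)** *Irreducibility.* We use a static form of the saturation idea of [8]. Let $f\in\mathcal M_1$ be a smooth real function, and let $q$ be the quadratic form of $H$. For $z\in H_0^1$,
$$q(e^{if}z)+q(e^{-if}z)-2q(z)=2\int|\nabla f|^2|z|^2 .$$
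Every unitary in $\mathcal M_1'$ preserves the left side, so $|\nabla f|^2\in\mathcal M_1$. By polarization all $Q_k$ lie in $\mathcal M_1$, and $\Psi_Q$ is invariant.

If $d\Psi_Q(x_0)$ is injective, there is a ball $B\Subset D$ about $x_0$ on which every map sufficiently $C^1$-close to $\Psi_Q$ is an injective immersion. If $x_0$ is as in the definition of $\mathcal O$, then also $\Psi_Q(x_0)$ has positive distance from the compact set $\Psi_Q(\bar D\setminus B)$. So all points near $x_0$ are alone in their classes, and Lemma 9 applies.

*Openness.* Both properties just used persist under small perturbations of $Q$.

*Density.* Fix $x_0\in D$. We have $Q_1=|\nabla Q|^2$. By induction, for $k\ge2$,
$$Q_k=2\,d^kQ[\nabla Q,\dots,\nabla Q]+(\text{a polynomial in derivatives of order less than }k).$$
Hence, if $\nabla Q(x_0)\ne0$, the covectors $dQ_1(x_0),\dots,dQ_{m-1}(x_0)$ can be prescribed successively by choosing $d^2Q(x_0),\dots,d^mQ(x_0)$. So $\det(dQ_0,\dots,dQ_{m-1})(x_0)$ is a nonzero polynomial in the Taylor coefficients of $Q$. After a small perturbation it does not vanish. Choose $B$ as above, and put $v=\nabla Q(x_0)\neq0$.

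Now add to $Q$ the function $\chi(x)\sum_{k=0}^mc_k((x-x_0)\cdot v)^k$, where $\chi\in C_c^\infty(B)$ equals $1$ near $x_0$. The map $c\mapsto\Psi(x_0)\in\mathbb R^{m+1}$ has a triangular, invertible differential at $c=0$. The set $\Psi(\bar D\setminus B)$ does not depend on $c$ and has measure zero in $\mathbb R^{m+1}$. So there are arbitrarily small $c$ for which $\Psi(x_0)$ avoids this set. The perturbed potential then belongs to $\mathcal O$.

**(iii)** A constant $Q$ gives a reducible pair. If $V$ and $Q$ are functions of $\rho_n$ with $n\ge2$, the restrictions of the odd $2L/n$-periodic functions form a nontrivial closed invariant subspace.

Conversely, let $Q$ be nonconstant. Let $K$ be the class of $0$, and put $\rho=d(\cdot,K)$ and $\ell=\max\rho>0$. Given $x$, apply Lemma 3 with $z$ a point of $K$ nearest to $x$, $z'=0$ and $w=x$. We obtain $x'\sim x$ with $x'\le\rho(x)=\rho(x')\le x'$. So the classes are the level sets of $\rho$, and $\rho(t)=t$ on $[0,\ell]$.

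The invariant function $\rho+d(\cdot,\{\rho=\ell\})$ equals $\ell$ on $[0,\ell]$, and hence everywhere. So every point lies in an interval of length $\ell$ on which $\rho$ runs affinely between $0$ and $\ell$. Distinct such intervals have disjoint interiors. Therefore $L=n\ell$ and $\rho=\rho_n$ for some $n\ge1$.

If $n=1$, Lemma 9 gives irreducibility. If $n\ge2$, then $Q$ is a function of $\rho_n$, and so is $V$ by Lemma 10.

**(iv)** Let $p,q$ be the two extremum points and $R$ the reflection. If $R$ preserves $D$, $V$ and $Q$, the pair is reducible.

Conversely, suppose the pair is reducible. The sets $\{p\}$ and $\{q\}$ are classes and $d$ is Euclidean, so $|x-p|$ and $|x-q|$ are invariant by Lemma 3. Thus the class of $x$ is contained in $\{x,Rx\}$. By Lemma 9, the closed set $\{x\in\bar D:Rx\in\bar D,\ Rx\sim x\}$ is dense, so it is $\bar D$. Hence $R$ preserves $D$ and $Q$. By Lemma 10 it also preserves $V$. ∎
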